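\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\F}{\mathcal F}
\newcommand{\Ha}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\vq}{v^{\rm q}}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}

\title{Propagation of chaos at the kinetic time for the incompressible Euler equation with a capillary surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
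We prove propagation of chaos for three-dimensional capillary water waves on a large torus, up to a fixed fraction of the kinetic time, and we show that the spectrum follows the kinetic equation of Zakharov and Filonenko. The result holds for the full quasilinear system, without truncation, noise or dissipation.
\end{abstract}

\section{Introduction}

This paper is about the statistics of an incompressible fluid on the time scale where wave turbulence takes place.

Start a weakly nonlinear Hamiltonian equation on a large torus from independent Gaussian Fourier modes. Wave turbulence predicts that the modes stay asymptotically independent and Gaussian, and that their variances solve a kinetic equation. The real test is the \emph{kinetic time}, when the variances have changed by an amount of order one. The classical examples in fluids are the gravity waves of Hasselmann \cite{Has} and the capillary waves of Zakharov and Filonenko \cite{ZF}.

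For the cubic Schr\"odinger equation, both predictions were proved by Deng and Hani \cite{DH1,DH2,DH3}, after the work of Lukkarinen and Spohn \cite{LS} at equilibrium. For quadratic models, we mention \cite{ACG,Ma}, which stop slightly before the kinetic time, \cite{ST}, which uses noise, and \cite{dSST}, on a semilinear Klein--Gordon system. De Suzzoni \cite{dS} proved propagation of chaos for quasi-solutions of a generic equation, and for small solutions of the incompressible Euler equation. That work concerns bounded times and leaves the kinetic time aside.

Fluid equations are quasilinear, so that Duhamel's formula cannot be iterated indefinitely. Deng, Ionescu and Pusateri \cite{DIP1,DIP2} combined energy estimates with diagrams to construct random gravity waves with a one-dimensional surface, for long times below the kinetic one. L\"u \cite{Lu} treated the quasilinear MMT model, also below the kinetic time. For the integrable Benjamin--Ono equation, \cite{AHS} compares the flow with the linear one up to a logarithmic factor from the kinetic time. The kinetic equations of water waves are studied for their own sake in \cite{NT,Wang,DIP3}, and \cite{DIP3} records their derivation as open. We derive the capillary one. To our knowledge, this is the first derivation of a wave kinetic equation at the kinetic time from a quasilinear fluid equation.

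The first part of the paper treats quasi-solutions. We expand around propagators built from the kinetic equation, in the spirit of Wyld \cite{Wyld} and of \cite{ESY}. As in \cite{ESY,DH1}, ladders must be estimated without logarithmic loss, and all other parts of a diagram must gain in proportion to their size. Here the diagrams have vertices of every degree, the collision frequency is unbounded and the dispersion relation is not quadratic. All the gains in the counting come from one inequality of Nash type.

The second part passes to the full equation. We compare low frequencies by diagrams, we use a normal form for the $L^2$ norm at high frequencies, and we only ask for a polynomial bound on a high Sobolev norm. This division is the one used in \cite{Lu}. The high norm is estimated through time derivatives, as for instance in \cite{RT}.

\subsection{Framework and results}

We consider an irrotational ideal fluid of infinite depth below the graph of $h(t,x)$, $x\in(\R/2\pi L\Z)^2$, with surface tension one and no gravity. Let $\psi$ be the trace of the velocity potential and $G(h)$ the Dirichlet--Neumann operator. The Euler equation becomes \cite{Lan}
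\begin{equation}\label{WW}
\partial_th=G(h)\psi,\qquad
\partial_t\psi=\nabla\cdot\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac{|\nabla\psi|^2}2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)} .
\end{equation}
We take $h$ of mean zero and $\psi$ modulo constants. We write \eqref{WW} as $\partial_tW=\F(W)$ with $W=(h,\psi)$. Its Hamiltonian is
\[
\Ha=\int\tfrac12\psi G(h)\psi+\sqrt{1+|\nabla h|^2}-1 .
\]
We use the classical local theory \cite{ABZ,Lan,IP}: a smooth datum has a unique smooth solution, which continues as long as its $H^{150}$ norm stays bounded.

We identify $W$ with $u=(|D|^{1/4}h+i|D|^{-1/4}\psi)/\sqrt2$. For $k\in L^{-1}\Z^2\setminus\{0\}$, set
\[
u^+_k=\frac1{2\pi L}\int u(x)e^{-ikx}dx,\qquad u^-_k=\overline{u^+_{-k}},\qquad\om(k)=|k|^{3/2}.
\]
The Taylor expansion of the Hamiltonian is
\[
\Ha=\sum_k\om(k)|u_k^+|^2+\sum_{m\ge3}\frac{(2\pi L)^{2-m}}{m!}\sum_{\s_j=\pm}\ \sum_{k_1+\dots+k_m=0}V^{\s_1,\dots,\s_m}_{k_1,\dots,k_m}\prod_ju^{\s_j}_{k_j},
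\]
with symmetric coefficients. The cubic one is
\[
V^{\s_1,\s_2,\s_3}_{k_1,k_2,k_3}=\frac1{2\sqrt2}\sum_{\rm cyclic}\s_1\s_2\,(k_1\cdot k_2+|k_1||k_2|)\Big(\frac{|k_1||k_2|}{|k_3|}\Big)^{1/4}.
\]
With $k_2=k-k_1$ and $n_i=n(\s_ik_i)$, the Zakharov--Filonenko equation is
\begin{equation}\label{ZF}
\partial_sn(k)=\frac1{4\pi}\sum_{\s_1,\s_2}\int\big|V^{-,\s_1,\s_2}_{-k,k_1,k_2}\big|^2\de_0\big(\s_1\om(k_1)+\s_2\om(k_2)-\om(k)\big)(n_1n_2-\s_2nn_1-\s_1nn_2)\,dk_1 .
\end{equation}
We fix a nonnegative $n_0\in C^2(\R^2\setminus\{0\})$ such that, for some $C_0,\beta_0>0$,
\[
|k|^{|a|}|\partial^an_0(k)|\le C_0e^{-\beta_0\om(k)},\qquad|a|\le2 .
\]
Let $n(s,k)$ be the local solution of \eqref{ZF} with datum $n_0$, constructed in Appendix \ref{appB}. The datum for \eqref{WW} is
\begin{equation}\label{data}
u^+_k(0)=\e\sqrt{n_0(k)}\,g_k,
\end{equation}
where the $g_k$ are independent standard complex Gaussian variables.

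\begin{theorem}\label{main}
Let $\lambda>2$ and $L=\e^{-\lambda}$. There exist $\tau,c>0$, depending only on $\lambda$ and $n_0$, such that the following holds for all small $\e$. On an event $\mathcal E$ of probability at least $1-\e$, the solution of \eqref{WW}, \eqref{data} is smooth on $[0,\tau\e^{-2}]$. For every $R\ge1$, uniformly in $t\in[0,\tau\e^{-2}]$ and in the $k_l$ and $\s_l$,
\[
\Big|\E\Big(\one_{\mathcal E}\prod_{l=1}^R\frac{u^{\s_l}_{k_l}(t)}\e\Big)-\sum_{\mathcal O\in\mathcal P_R}\prod_{\{l,l'\}\in\mathcal O}\one_{\s_l=-\s_{l'},\,k_l=-k_{l'}}\ n(\e^2t,\s_lk_l)\Big|\le C_R\,\e^c,
\]
where $\mathcal P_R$ is the set of pairings of $\{1,\dots,R\}$.
\end{theorem}

\begin{remark}
For $R=2$, this gives $\e^{-2}\E(\one_{\mathcal E}|u_k^+(t)|^2)=n(\e^2t,k)+O(\e^c)$, which is the derivation of \eqref{ZF}. The other moments say that distinct modes are asymptotically independent Gaussian variables. No isotropy is assumed.
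\end{remark}

\begin{remark}
The condition $\lambda>2$ means that the torus is larger than the distance travelled by a wave in one kinetic time. The total energy, of order $\e^2L^2$, tends to infinity. As in \cite{DH1}, the constant $\tau$ is small: we do not cover the whole lifespan of \eqref{ZF}.
\end{remark}

\subsection{Notations}

The parameters $m_0,\theta,B,Z,A,\tau$ are chosen in this order, and $\e$ is taken small last. Among them $\theta$ and $\tau$ are small and the others are large. We set
\[
\ell=\ln\tfrac1\e,\quad T=\tau\e^{-2},\quad\de=\tfrac1T,\quad E=A\ell,\quad E_1=A^{2/3}\ell,\quad E_2=A^{5/6}\ell,\quad\kappa=\tfrac\theta A,\quad\beta'=A^{-1/2}.
\]
The constants $C,c,\beta$ depend only on $\lambda$ and $n_0$. Once $m_0$ and $\theta$ have been fixed, in Subsection \ref{sum}, $C$ and $c$ may depend on them. The constant $C_*$ may depend on all the parameters except $\tau$. We write $X\preceq Y$ for $|X|\le\e^{-C\theta}Y$.

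We fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The Dirac mass is $\de_0$, and $\pi_\eta(\zeta)=\frac\eta{\pi(\zeta^2+\eta^2)}$ is the Cauchy density. We call $\om(k)$ the \emph{energy} of the momentum $k$. The smallest and the largest modulus of the three momenta of a cubic interaction are $k_{\min}$ and $k_{\max}$, and $\varpi=(k_{\min}+\de)^{5/4}$.

\section{Quasi-solutions at the kinetic time}

\subsection{Setting}

Let $S\psi=\nabla_{x,y}e^{y|D|}\psi$, which is an isometry from $\dot H^{1/2}$ to $L^2(y<0)$. Let $\Pi$ be the orthogonal projection on the gradients of functions that vanish at $y=0$. Flattening the domain by a vertical translation turns the Dirichlet form into $\int(1+a)\nabla\Phi\cdot\nabla\Phi$, where the matrix $a$ is a polynomial in $\nabla h$ without constant term. Hence
\begin{equation}\label{DN}
G(h)=|D|+S^*a(1+\Pi a)^{-1}S .
\end{equation}
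Expanding and testing on exponentials gives the first of the bounds
\begin{equation}\label{V}
|V_{k_1,\dots,k_m}|\le m!\,C^m\prod_j|k_j|^{3/4},\qquad|V_{k_1,k_2,k_3}|\le Ck_{\min}^{5/4}k_{\max}.
\end{equation}
The second follows from $2(k_1\cdot k_2+|k_1||k_2|)=|k_3|^2-(|k_1|-|k_2|)^2$. Each Taylor coefficient of $G(h)$ is a polynomial in $h$, $D$ and $|D|$, see \cite{CS}. In particular the coefficients $V$ do not depend on $L$, and they are homogeneous and invariant under rotations.

We use three facts on resonances, proved in Appendix \ref{appA}. Let $\Omega=\pm\om(k)\pm\om(q)\pm\om(k-q)$ and $\alpha\in\R$, and restrict all momenta to the ball of radius $\ell$. Then
\begin{gather}
\int\one_{|\Omega-\alpha|\le\de}\,dq\le\frac{\ell^C\de}{|k|+\de},\label{G1}\\
\int\varpi\,\an q^2\an{k_{\max}}^2e^{-\beta\om(q)}\one_{|\Omega-\alpha|\le\de}\,dq\le C\de\an{\om(k)}.\label{G2}
\end{gather}
Moreover, the operator $P$ with kernel $P(k,q)=\de^{-1}\varpi\one_{|\Omega-\alpha|\le\de}$ and its transpose satisfy
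\begin{equation}\label{G3}
\|Pf\|_1\le\ell^C\|f\|_1,\qquad\|Pf\|_2\le\ell^C\|f\|_2^{1-c}\|f\|_1^c .
\end{equation}

In the rest of this section we keep only the modes with $\om\le2E$, and we multiply each coefficient $V$ by $\prod_j\chi(\om(k_j)/E)$. Let $\F_E$ be the resulting vector field. The substitution $u=\e zv$ gives
\begin{equation}\label{eqv}
\partial_tv^\s_k+i\s\om(k)v_k^\s=-i\s\sum_{m\ge2}\frac1{m!}\Big(\frac{\e z}{2\pi L}\Big)^{m-1}\sum V^{-\s,\s_1,\dots,\s_m}_{-k,k_1,\dots,k_m}\prod_jv^{\s_j}_{k_j}.
\end{equation}
Let $v(z)=\sum z^jv_j$ be the formal solution with datum $u(0)/\e$. The term $v_j$ is a polynomial of degree $j+1$ in the Gaussian variables. The \emph{quasi-solution} is $\vq=\sum_{j\le N}v_j$, with $N=\lfloor\ell^2\rfloor$.

Let $\sum z^j\M_j$ be the formal operator that maps a source term to the solution, with zero datum, of the linearization of \eqref{eqv} at $v(z)$. It acts on $L^2([0,T];L^2)$.

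\begin{proposition}\label{quasi}
The following holds for $t\in[0,T]$ and $j\le N$.
\begin{enumerate}
\item[(i)] $\E|v^\s_{j,k}|^2\le CZ^{-2j}$ and $\E\|\M_j\|^2\le\e^{-C}Z^{-2j}$.
\item[(ii)] $\one_{\om(k)\ge E_1}\E|v^\s_{j,k}|^2+\E\|\one_{\om\le E_2}\M_j\one_{\om\ge E/2}\|^2\le\e^{10B}Z^{-2j}$.
\item[(iii)] $\E\big((\vq)^\s_k(\vq)^{\s'}_{-k}\big)=\one_{\s'=-\s}\,n(\e^2t,\s k)+O(\e^c)$. For $3\le R\le2\ell$, the joint cumulants of order $R$ of the modes of $\vq$ are at most $\e^{cR}$.
\item[(iv)] Let $X=L^{-1}\sum b^\s_k(\vq)^\s_k$ with $|b_k^\s|\le\an k^3$. Then $\E|X|^2\le C$, and for $3\le R\le2\ell$ the cumulant of order $R$ of $X$ is at most $\e^{cR}$.
\end{enumerate}
\end{proposition}

By translation invariance, a cumulant vanishes unless its momenta add up to zero. In particular the modes are centred.

\subsection{Diagrams and expectations}

For $k_1+k_2=k$, write $V=V^{-\s,\s_1,\s_2}_{-k,k_1,k_2}$ and $\Omega=\s_1\om(k_1)+\s_2\om(k_2)-\s\om(k)$. For $f=(f^+,f^-)$, set
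\begin{align*}
Q^\s[f](k)&=\frac1{4\pi}\sum_{\s_1,\s_2}\int|V|^2\de_0(\Omega)f^{\s_1}(k_1)f^{\s_2}(k_2)\,dk_1,\\
\gamma^\s[f](k)&=\frac\s{4\pi^2}\sum_{\s_1}\int\Big(\sum_{\s_2}\frac{\s_2|V|^2}{0+i\Omega}+\frac i2V^{-\s,\s,\s_1,-\s_1}_{-k,k,k_1,-k_1}\Big)f^{\s_1}(k_1)\,dk_1 .
\end{align*}
The limiting covariance of $v(z)$ and $v(z')$ will be the solution of
\begin{equation}\label{nzz}
\partial_sn^\s_{z,z'}=zz'Q^\s[n_{z,z'}]-\big(z^2\gamma^\s[n_{z,z}](k)+z'^2\gamma^{-\s}[n_{z',z'}](-k)\big)n^\s_{z,z'},\qquad n_{z,z'}^\s(0,k)=n_0(\s k).
\end{equation}
By Appendix \ref{appB}, it is holomorphic for $|z|,|z'|\le Z$ and $|s|\le20\tau$, and
\begin{equation}\label{kin}
|n_{z,z'}|\le Ce^{-20\beta\om},\qquad|Q[n_{z,z'}]|\le C\om e^{-20\beta\om},\qquad|\gamma[n_{z,z}]|\le C\om .
\end{equation}
The same bounds hold after applying $|k|\nabla_k$, and $n^\s_{1,1}(s,k)=n(s,\s k)+O(\e^c)$. Define
\begin{align}
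\mathsf R^\s_z(k;t,s)&=\one_{t\ge s}\exp\Big(-i\s\om(k)(t-s)-z^2\int_{\e^2s}^{\e^2t}\gamma^\s[n_{z,z}](k)\Big),\notag\\
\mathsf C^\s_{z,z'}(k;t,s)&=\mathsf R(t,0)\,n_0(\s k)\,\mathsf R'(s,0)+\e^2zz'\int_0^\infty\mathsf R(t,y)\,Q^\s[n_{z,z'}(\e^2y)]\,\mathsf R'(s,y)\,dy,\label{C}
\end{align}
where $\mathsf R=\mathsf R^\s_z(k)$ and $\mathsf R'=\mathsf R^{-\s}_{z'}(-k)$. By \eqref{nzz}, $\mathsf C=\mathsf R(t,s)n^\s_{z,z'}(\e^2s)$ for $t\ge s$, and symmetrically for $t\le s$. We use these last formulas to extend $\mathsf C$ to negative times.

Add $\e^2z^2\gamma v$ to both sides of \eqref{eqv}. Add also to the right side two independent formal Gaussian sources, with covariances $\pm\e^2zz'Q\,\de_0(t-s)$. Since these covariances cancel, no expectation computed by Wick's formula changes. We put the source with the plus sign in the linear part, whose response is then $\mathsf R$ and whose covariance is $\mathsf C$.

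Now iterate Duhamel's formula and apply Wick's formula. The joint cumulant of the modes $v^{\s_l}_{k_l}(t;z_l)$, $1\le l\le R$, becomes a sum over the connected pairings of $R$ trees. This is an identity of formal series in the $z_l$. Besides the vertices coming from \eqref{eqv}, there are two vertices of degree two, the \emph{counterterms} $\e^2z^2\gamma$ and $-\e^2zz'Q$.

Consider the pairs of cubic vertices joined by two edges, and the quartic vertices with a loop. These subgraphs are disjoint. Collapse each of them to a vertex of degree two. Then group the terms that give the same collapsed graph. In this way, every vertex of degree two stands for the sum of the double edges, the loop and the counterterm that fit at its place. We call this sum an \emph{insertion}, and we regard the insertions as part of the edges. Finally, we identify the roots of the $R$ trees. We obtain the following objects.

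\begin{definition}\label{diagram}
A \emph{diagram} is a graph $\Gamma$ with a root $o$ of degree $R$, such that $\Gamma-o$ is connected or $\Gamma$ is a single loop. Every other vertex $x$ has degree at least three, a time $t_x\in[0,T]$, and exactly one outgoing \emph{retarded} edge. Following the retarded edges leads to $o$. The other edges are \emph{correlation} edges. An edge is \emph{pure} if it carries no insertion, and \emph{defective} otherwise. No two cubic vertices are joined by two pure edges, and no quartic vertex has a pure loop.
\end{definition}

A pure edge has the kernel $\mathsf R$ or $\mathsf C$, and a vertex in the $l$-th tree has the factor $\mp i(\e z_l/2\pi L)^{\deg x-2}V$. The \emph{amplitude} is the product of these, integrated over the times and summed over the momenta, times a symmetry factor at most one. Momentum is conserved at each vertex and never vanishes, so $\Gamma$ has no bridge.

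The \emph{order} of $\Gamma$ is $\sum_x(\deg x-2)$ plus twice the number of insertions. We keep only the diagrams of order at most $\ell^4$. Their sum $\mathcal K(z_1,\dots,z_R)$ is holomorphic for $|z_l|\le Z$, and it has the Taylor coefficients of the formal cumulant up to degree $\ell^4$. It is therefore enough to bound $\mathcal K$.

\subsection{Integration in time}

We write every kernel as a superposition of exponentials. A \emph{shift} is a real variable integrated against a positive measure that does not depend on the momenta.

\begin{lemma}\label{pure}
For $t,s\in[0,T]$,
\[
\mathsf C(t,s)=e^{-i\s\om(t-s)}\iint b\,e^{i\zeta(t-s)+i\zeta's}\pi_\de(\zeta)\pi_\de(\zeta')\,d\zeta d\zeta',\qquad|b|\le Ce^{-16\beta\om}.
\]
If $\eta\ge(1+\kappa\om/2)\de$ and $\mu\in\R$, then, with $|b_1|+|b_2|\le C$,
\[
\int_0^t\mathsf R(t,s)e^{-\eta(t-s)}e^{i(\mu-\s\om)s}ds=\frac{e^{-i\s\om t}}{|\mu|+\eta}\int\big(b_1e^{i(\mu+\zeta)t}\pi_\de(\zeta)+b_2e^{i\zeta t}\pi_\eta(\zeta)\big)d\zeta .
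\]
The coefficients $b,b_1,b_2$ do not depend on the times.
\end{lemma}

\begin{proof}
As a function of $(t-s,s)$, $e^{i\s\om(t-s)}\mathsf C$ is continuous, and it is smooth at scale $T$ on each side of $t=s$. Cut it off at scale $T$ and integrate by parts twice in each variable.

For the second formula, cut $\gamma$ off smoothly outside $[0,\tau]$ and let $\rho=e^{i\s\om(t-s)}\mathsf R$. Since $\tau$ is small, $\e^2Z^2|(\tau\partial_s)^j\gamma|\le\eta/2$ for $j\le3$. The left side is $e^{-i\s\om t}$ times
\[
e^{i\mu t}f(t)-\rho(t,0)e^{-\eta t}f(0),\qquad f(t)=\int_0^\infty\rho(t,t-y)e^{-(\eta+i\mu)y}dy .
\]
An integration by parts gives $|\partial_t^jf|\le C\de^j/(|\mu|+\eta)$ for $j\le2$. It remains to take the Fourier transforms of $\chi(|t|/T)f(t)$ and of $\rho(|t|,0)e^{-\eta|t|}$.
\end{proof}

\begin{lemma}\label{defect}
On $[0,T]^2$, the kernel of an edge with $j\ge1$ insertions has the form
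\[
\sum_{\pm,\pm}\int b\,e^{i(\pm\om+\zeta)t+i(\pm\om+\zeta')s}\,dM(\zeta,\zeta').
\]
The measure $M$ does not depend on the momentum and has mass at most $\e^{cj}$. We have $|b|\le1$, and $|b|\le e^{-8\beta\om}$ for a correlation edge.
\end{lemma}

\begin{proof}
Multiply each kernel by $\chi(|t|/T)\chi(|s|/T)$ and write it as
\[
\iint a(\zeta,\nu)e^{i\zeta t-i\nu(t-s)}\pi_\de(\zeta)\,d\zeta d\nu .
\]
Put $[x]=1+|x|/\de$. For $\mathsf R^\s$ we have $a\preceq\de^{-1}[\nu-\s\om]^{-1}$. We call $\s\om$ the \emph{shell} of $\mathsf R^\s$; that of its transpose is $-\s\om$. By \eqref{C}, each insertion lies between two retarded propagators. We claim that an insertion satisfies
\begin{equation}\label{ins}
a\preceq\de,\qquad\text{and}\qquad|a|\le\e^c\de\quad\text{if $\nu$ is within $C\e$ of both shells}.
\end{equation}

Before the Fourier transform in $t$, a double edge gives one or two terms of the form
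\[
\frac{\e^2}{(2\pi L)^2}\sum_{k_1}VV'\,J\big(k_1,\s_1\om(k_1)+\s_2\om(k_2)-\nu\big),\qquad J(k_1,x)=\int_0^\infty e^{-ixy}F(k_1,t,y)\,dy,
\]
where $F$ is smooth and compactly supported at scale $T$ in $(t,y)$. We have $J\preceq(|x|+\de)^{-1}$ and $\partial_xJ\preceq(|x|+\de)^{-2}$. The difference $J-F|_{y=0}/(\de+ix)$ is $\preceq\pi_\de(x)$ and has integral zero in $x$. By the first bound in \eqref{G3}, the sum is $\preceq\de$, and so are its images under $(T\partial_t)^i$, $i\le4$. This proves the first part of \eqref{ins}, the loop and the counterterm being clear.

Let $c_1>0$ be small. The region $k_{\min}\le\e^{c_1}$, cut off smoothly, contributes $\preceq\e^{c_1}\de$. This also holds for the loop, by \eqref{V}, and for the counterterm, by \eqref{dyadic} below. So we may assume $|k|\ge\e^{c_1}$, and then the two shells coincide. On the remaining region, replacing the sums by integrals costs $\preceq\de\e^{-Cc_1}T/L$. There the amplitudes are Lipschitz and $\Omega$ is a coordinate near its zero set, with constants $\preceq\e^{-Cc_1}$; see Lemma \ref{geom}. By the Plemelj formula, we can replace $J$ by $F|_{y=0}/(0+i\Omega)$ at a cost $\preceq\de\e^{1-Cc_1}$. By the definitions of $\gamma$ and $Q$, the result and the loop cancel the counterterm exactly. Interpolation with the bound on four derivatives in $t$ gives \eqref{ins}.

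By \eqref{ins}, an insertion is at most $\e^c\de$ times a product of factors $[x]^{1/10}$. Here $x$ runs over the distances of its two neighbours to their shells, and over the shifts that separate the three frequencies. Each $x$ is used by at most two insertions, and $[\zeta]^{1/5}$ is integrable against $\pi_\de$.

Let $\mu,\mu'$ be the distances to the shell of the two outermost propagators. For a retarded edge, one frequency remains to be integrated, with a density at most
\[
\e^{cj}\de^{-1}([\mu][\mu'])^{-4/5}\le\e^{cj}\de^{-1}\big([\mu]^{-8/5}+[\mu']^{-8/5}\big).
\]
We take $\mu$ as a shift in the first term and $\mu'$ in the second.

A correlation edge consists of two retarded chains joined through a source. If the source is $n_0$ at time zero, the previous case applies. Otherwise the source is $\e^2zz'Q$ or an insertion, restricted to positive times. This restriction brings two variables $\zeta_1,\zeta_2$, with densities at most $C\de^{-1}[\zeta_i]^{-1}$. We are left with three integrations and the density $\e^{cj}\de^{-3}([\mu][\mu'][\zeta_1][\zeta_2])^{-4/5}$. The last product is bounded by the sum of the four products of three brackets, with exponent $-16/15$. In each term we take these three quantities as shifts. Finally, the source carries the factor $e^{-8\beta\om}$, since $\om(k_1+k_2)\le\sqrt2(\om(k_1)+\om(k_2))$.
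\end{proof}

To use Lemma \ref{pure} we need damping. Take a directed path of pure retarded edges from $x$ to $y$, and a \emph{rate} $\eta$. Multiplying each of its kernels by $e^{-\eta(t-s)}$ is compensated by the factor $e^{\eta T}e^{-\eta|t_x|}e^{-\eta|T-t_y|}$. This amounts to a \emph{cost} $e^{\eta T}$ and two shifts of law $\pi_\eta$. We will choose a family of such paths. We let $\eta_e$ be the sum of the rates of those that contain $e$, and $\eta_e=\de$ if $e$ is defective.

We integrate the times in the direction of the retarded edges. Up to a factor $C_*^{\rm order}$ and the costs, the amplitude is then bounded by integrals over the shifts of
\begin{equation}\label{major}
L^{2-R}\int\prod_x\e^{\deg x-2}|V_x|\prod_{e\ \rm correlation}e^{-8\beta\om(k_e)}\prod_{e\ \rm retarded}\frac1{|\mu_e|+\eta_e}\ dk .
\end{equation}
The \emph{modulation} $\mu_e$ of the edge that leaves $x$ is given by
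\begin{equation}\label{mod}
\mu_e=\Omega_x+\sum\mu_{e'}+\text{shifts},\qquad\Omega_x=\sum_{e''\ni x}\pm\om(k_{e''}).
\end{equation}
The first sum runs over some of the retarded edges that enter $x$. A pure edge has opposite signs in the phases $\Omega$ of its two ends.

In \eqref{major} we have replaced the sum over the $F$ free momenta by an integral, using $\sum_x(\deg x-2)=2F+R-2$. Accordingly, $|V_x|$ stands for the bound \eqref{V} with $|k|+\de$ in place of $|k|$. This is legitimate because moving the free momenta inside a lattice cell changes all momenta and modulations by at most $\ell^C/L\ll\de$.

To \emph{discretize} an edge is to use
\[
\frac1{|\mu_e|+\eta_e}\le\frac C\de\sum_{j\in\Z}\frac1{1+|j|}\one_{|\mu_e-j\de|\le\de}.
\]
For fixed shifts, $\mu_e$ ranges in an interval of length $\ell^C$, so the sum over $j$ costs $C\ell$. If all the retarded edges at $x$ are discretized, \eqref{mod} gives a \emph{constraint} $|\Omega_x-\alpha_x|\le C\de\deg x$ with $\alpha_x$ constant. We subdivide it into constraints of width $\de$.

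Except in the cores defined below, each pure retarded edge is a path by itself, of rate $(1+\kappa E)\de$, and every retarded edge is discretized. Up to a factor $\e^{-C\theta\deg x}$, a vertex then has the weight
\begin{equation}\label{weight}
\e^{\deg x-4}\,\varpi_x\one_{|\Omega_x-\alpha_x|\le\de},\qquad\text{where $\varpi_x=1$ if $\deg x\ge4$}.
\end{equation}

\subsection{Ladders}

\begin{definition}
A \emph{column} is a quartic vertex, or two cubic vertices joined by an edge, the \emph{rung}. Its four other edges are split into a left pair and a right pair, and each cubic vertex has one edge in each pair. A \emph{ladder} is a sequence of disjoint columns in $\Gamma-o$ such that the right pair of each is the left pair of the next. These shared edges and the rungs must be pure. The pairs are called \emph{cells}. All cells carry the same total momentum $p$.
\end{definition}

Take a family of disjoint ladders, each with at least $3m_0+2$ columns. The \emph{interior} of such a ladder consists of all its columns but the first and the last. Contract each interior to one quartic vertex, and call the result $\Gamma'$. We select a family that minimizes $\sum(\deg x-2)$ in $\Gamma'$.

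\begin{lemma}\label{short}
No ladder of $\Gamma'$ has more than $3m_0+8$ columns.
\end{lemma}

\begin{proof}
Suppose that a contracted vertex $x$ is a column of such a ladder, other than an end column. Then its neighbours in that ladder are the two columns that were kept next to it. Indeed, otherwise each neighbour contains one cubic vertex from each kept column, and these four vertices and $x$ form a component of $\Gamma'$ without the root.

Remove two columns at each end of the ladder. Then put back those needed to complete the triples, formed by a contracted vertex and its kept columns, that meet the rest. The result lifts to a ladder of $\Gamma$ that contains every selected ladder it meets. Selecting it instead of them contradicts minimality.
\end{proof}

A \emph{block} consists of $m_0$ consecutive columns with the weights \eqref{weight}. We take $m_0$ divisible by four.

\begin{lemma}\label{block}
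For fixed momenta in its two end cells, the integral of a block is at most $\ell^{Cm_0}\de^{-\vartheta}\de/(|p|+\de)$, where $\vartheta=Ce^{-cm_0}$.
\end{lemma}

\begin{proof}
For fixed $p$, a cell is described by one momentum and a column is an integral operator. A cubic column is dominated by $\ell^CP$, with $P$ as in \eqref{G3}. A quartic one has a bounded kernel, so it satisfies \eqref{G3} too.

Up to powers of $\ell$, a row of one kernel has $L^1$ norm at most $1$ and $L^2$ norm at most $\de^{-1/2}$. After $i$ more columns, its $L^2$ norm is at most $\de^{-(1-c)^i/2}$. By the Cauchy--Schwarz inequality, each half of the block has a kernel at most $\ell^{Cm_0}\de^{-\vartheta/2}$. The sum of the constraints of the first half is a constraint on $\om(k)\pm\om(p-k)$, where $k$ describes the middle cell. We conclude by \eqref{G1}.
\end{proof}

For each selected ladder we distinguish the cases $|p|\le\e$ and $|p|>\e$. In the first case, its interior consists of a block, a \emph{core}, and another block. The two edges of a cell then have almost the same energy. We now describe the core.

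Cut the core at every cell, other than its end cells, that contains a correlation edge. The pieces are called \emph{segments}. At least one retarded edge leaves each segment. So if a cut contains no edge directed to the left, the next cut contains an edge directed to the right. It follows that there is a segment, the \emph{source}, towards which no edge of a cut is directed. The source and the two end segments are \emph{exceptional}. The others are \emph{regular}: exactly one retarded edge leaves each of them, on the side away from the source.

A \emph{junction} is a column that is quartic or has a retarded rung. One retarded edge leaves a junction, and two leave any other column. In a segment with $m$ columns, the $m-1$ intermediate cells contain $2(m-1)$ retarded edges, and at least one more leaves the segment. Hence a segment has at most one junction.

An intermediate cell of a segment is \emph{deep} if it is not adjacent to the junction. A column is \emph{deep} if both its cells are. The deep cells of a segment form at most two runs, and each run consists of two directed paths, its \emph{rails}. We set
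\[
Y=\sum_{e\ \rm correlation}\om(k_e)+\sum_{\rm deep\ columns}|\om(k)-\om(k')|,
\]
where $k,k'$ are the momenta on one rail on the two sides of the column. Let $Y_S$ be the part of $Y$ attached to a subgraph $S$.

In a regular segment $S$, every cell can be reached from an end cell by crossing only correlation rungs, and all but five columns are deep. Therefore, if we include the end cells in $S$,
\begin{equation}\label{regular}
\text{all energies in a regular segment $S$ are at most }C(Y_S+1).
\end{equation}

\begin{proposition}\label{ladder}
Let $\Lambda$ be the interior of a selected ladder, with $m$ columns. Fix the momenta, shifts and discretized modulations of its four outer edges. For a suitable choice of paths, the integral of the factors of \eqref{major} attached to $\Lambda$, with the costs and the additional weight $e^{\beta'Y_\Lambda}$, is at most
\[
\e^{-C(\vartheta+m_0\theta)}\frac\de{|p|+\de}\times
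\begin{cases}(C_*\tau)^{m-2m_0}&\text{if }|p|\le\e,\\ \e^{m/(4m_0)}&\text{if }|p|>\e.\end{cases}
\]
\end{proposition}

\begin{proof}
If $|p|>\e$, cut $\Lambda$ into $\lfloor m/m_0\rfloor\ge3$ blocks, and place the remaining columns between two of them. These columns are integrated by \eqref{G3}. By Lemma \ref{block}, one block gives $\de/(|p|+\de)$ and each of the others gives $\e^{1/2}$.

Let $|p|\le\e$. The edges that leave the core will be discretized. By Lemma \ref{block} for the two blocks, it suffices to integrate the core over the momenta of all its cells, at fixed $p$. We order the segments away from the source. The modulation of an edge that enters a segment is then, up to $O(\de)$, a constant or a function of the variables of earlier segments. We fix these modulations and the first cell of the segment. We claim that a segment with $m$ columns gives $(C_*\tau)^m$ if it is regular, and $\preceq(C_*\tau)^m$ if it is exceptional. This claim implies the proposition.

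\emph{Step 1: the paths.} In a regular segment, let $j$ be the smallest integer above all its energies. In an exceptional one, let $j=3E$. Cover the retarded edges that start in the segment by at most $C$ paths of rate $(1+\kappa j)\de$. This costs $Ce^{C\kappa j}$, which is $\preceq1$. We replace $e^{\beta'Y}$ by $e^{3\beta'Y}$. By \eqref{regular}, and since $\kappa\ll\beta'$, this pays the cost of each regular segment and leaves a factor $e^{-c\beta'j}$ for the sum over $j$.

On each side of the source, take a vertex in the first column of the first regular segment, and follow the retarded edges until they leave the last regular segment. This path, the \emph{spine}, crosses each of the cells in between exactly once. We give it the rate $\kappa E\de=\theta\ell\de$. The two spines cost $\e^{-2\theta}$.

\emph{Step 2: exceptional segments and long regular segments.} The two denominators of a deep cell satisfy
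\[
\frac1{(|\mu|+\eta)(|\mu'|+\eta')}\le\frac\pi{\sqrt{\eta\eta'}}\sqrt{\pi_\eta(\mu)\pi_{\eta'}(\mu')},\qquad\sqrt{\eta\eta'}\ge\kappa\de\sqrt{jE}.
\]
In each run, the product of the square roots is at most $\prod\pi_\eta(\mu)+\prod\pi_{\eta'}(\mu')$, where each product runs along one rail. In each term we discretize the rail that remains. As $\pi_\eta$ is integrable, this gives $C/\de$ per edge, with no logarithm. We also discretize the boundedly many edges outside the deep cells, at a cost $\ell^C$. Every cubic column now has a constraint at one of its vertices at least.

We next remove the weight of a deep column with rung momentum $q$. In all cases,
\[
3\beta'|\om(k)-\om(k')|\le C\beta'E^{1/3}|q|\le\beta\om(q)+C\beta'^3E\le\beta\om(q)+\theta\ell .
\]
If the constraint of the column has $|\alpha|\le1$, then $|\om(k)-\om(k')|\le\om(q)+3$, and the term $\theta\ell$ can be replaced by $1$. Now $\alpha$ is a sum of boundedly many shifts and discretized modulations. Each of these has a Cauchy law of width at most $C\ell\de$ and occurs in boundedly many columns. So $|\alpha|>1$ has mass at most $\e$, and the extra factors $\e^{-\theta}$ integrate to $C^m$.

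We integrate the cells by \eqref{G2}, the last one first. A column together with a deep cell gives
\[
C_*\,\e^2\cdot\frac1{\kappa\de\sqrt{jE}}\cdot\frac1\de\cdot\de j\le C_*\tau\sqrt{j/E}.
\]
The segment therefore gives $\ell^C(C_*\tau)^m(j/E)^{m/2}$. This proves the claim for exceptional segments. For a regular one, we sum over $j\le3E$ against $e^{-c\beta'j}$. The factor $\ell^C$ is absorbed if $m\ge m_1$, where $m_1$ is an absolute constant.

\emph{Step 3: regular segments with $m<m_1$.} All energies, and $Y_S$, are now bounded by a constant times one plus the sum of the energies of the correlation edges. The exponential weights thus absorb $e^{3\beta'Y_S}$ and the growth of the coefficients. In each of the $m$ cells after the first, bound the factor of the spine edge by $(\theta\ell\de)^{-1}$. Discretize the other retarded edges that start in the segment, including a retarded rung. There is one for each cubic column, and each gives $C\ell/\de$.

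Each cubic column again has a constraint. If the rung is a correlation edge, use the vertex that is not on the spine. In a junction, use the vertex where the rung starts. The spine may enter that vertex from the previous cell. But that cell contains no edge directed backwards, since the only edge that leaves the junction goes forwards. So the incoming modulation depends only on earlier cells.

Integrating the last cell first, each cubic column gives $C\de$ and each quartic column gives $C$. Altogether, a column contributes at most $C_*\e^2(\theta\ell\de)^{-1}\ell\le C_*\tau$.
\end{proof}

Let $k,k'$ describe the two end cells of $\Lambda$, and let $\Omega=\om(k)-\om(p-k)+\om(k')-\om(p-k')$. Since $|\Omega|\le\ell|p|$, we have $\de/(|p|+\de)\le\ell\de/(|\Omega|+\de)$. After one more discretization, the contracted vertex has the weight \eqref{weight} of a quartic vertex.

\subsection{Graphs without long ladders}

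Assume that $\Gamma'$ has a vertex other than $o$. Let $r'$ be the sum of the degrees of these vertices, and $d'$ the same sum over the vertices of degree at least five. Let $n_3$ be the number of cubic vertices and $d$ the number of defective edges. Let $I$ be the integral of the product of the weights \eqref{weight}, with the momenta at the root fixed.

\begin{proposition}\label{count}
Uniformly in the $\alpha_x$,
\begin{align}
I&\le\ell^{Cr'}\e^{2-R+d'/5},\label{I1}\\
I&\le\ell^{Cr'}\e^{2-R+cr'/m_0-C(d+d'+R-2)}.\label{I2}
\end{align}
The integral of $I$ over the $R-1$ free momenta at the root is at most $\ell^{Cr'}\e^{R-2}$.
\end{proposition}

\begin{proof}[Proof of \eqref{I1} and of the last statement]
We omit powers of $\ell$. Decompose $\Gamma'$ into its $2$-connected components, a loop being one of them. Their momenta are independent. The root and each cubic vertex lie in a single component.

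Number the vertices of each component that is not a loop, so that the one nearest to $o$ is last, one of its neighbours is first, and every other vertex has an earlier and a later neighbour. Such a numbering exists by \cite{LEC}. Reveal the momenta vertex by vertex, in this order or in the opposite one. At each vertex, the momenta of the new edges are free apart from their sum, because the remaining vertices span a connected graph. By \eqref{G1}, the constraint gives a factor $\de$ if the vertex is cubic with at least two new edges. It also does so if the vertex has at least three new edges and all its other edges are known.

Every cubic vertex gives $\de$ in at least one of the two orders. Fixing the momenta at the root changes nothing when $o$ comes first. When $o$ comes last, it removes $R-1$ free momenta. At least one of them is removed at the first vertex, which had at least two. So at most $R-2$ cubic vertices lose their factor. Choosing the better order in each component, we get $\de^{(n_3-R+2)/2}$. This proves \eqref{I1}.

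Now integrate at the root too. Use the first order, and treat the components farthest from $o$ first. Let $i_x$ be the number of half-edges at $x$ that are known when $x$ is reached in the component leading to $o$. Let $l$ be the number of loops, so that $\sum_x(\deg x-2i_x)=R-2l$. We use the constraint whenever $i_x\le1$. The exponent of $\de$ is then
\[
\sum_x\Big(\frac{\deg x}2-2+\one_{i_x\le1}\Big)=\frac R2-l+\sum_x(i_x-2+\one_{i_x\le1}).
\]
If $b_x$ components hang from $x$, each adds at least two to $i_x$. So the last summand is at least $b_x$, or $b_x-1$ if $x$ is a first vertex. With $b$ components, $\sum b_x=b-1$ and there are $b-l$ first vertices. The exponent is thus at least $R/2-1$.
\end{proof}

\begin{proof}[Proof of \eqref{I2}]
\emph{Step 1: the unknown edges.} Fix the momenta of the edges at the root, of the defective edges, and of the edges at vertices of degree at least five. The edges whose momenta are not yet determined form a graph $H$ without bridges. Let $F$ be its cycle rank. To \emph{delete} an edge is to fix its momentum and to remove from $H$ all the edges that become determined. This lowers $F$ by one. We will integrate in the order opposite to that of the deletions.

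A vertex of $H$ is \emph{active} if its degree in $H$ is smaller than in $\Gamma'$. Give one \emph{credit} to each quartic vertex of $H$, and let $q$ be the number of credits present in $H$. Initially,
\[
F-q\ge\tfrac12(n_3-R+2)-d-d' .
\]

\emph{Step 2: the moves.} A \emph{simple move} deletes an edge, of momentum $k$, at an active vertex $x$. It extracts a function $\phi(k)$ as follows.
\begin{itemize}
\item If $x$ has a credit and degree two in $H$, spend the credit and take $\phi=1$.
\item If $x$ has a credit and degree three in $H$, let $p_x=\pm k+{\rm const}$ be the total momentum of its two other edges. Spend the credit, take $\phi=(|p_x|+\de)^{-1}$, and multiply the constraint of $x$ by $|p_x|+\de$.
\item If $x$ has no credit, it has degree two. Write its constraint, with its factor $\varpi_x$ or $|p_x|+\de$, as $\de\phi$.
\end{itemize}
By \eqref{G1}, in all cases $\|\phi\|_1\le\ell^C$ and $\|\phi\|_2\le\ell^C\de^{-1/2}$. So each simple move spends a credit or yields $\de$.

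A \emph{double move} consists of two deletions that use two different active vertices, in one of the following situations.
\begin{itemize}
\item The two deleted edges meet at a vertex $y$ of degree three in $H$. If $y$ is active, it is one of the two vertices used.
\item A vertex $y$ has degree four. The first deletion removes a cycle through $y$ whose other vertices have degree two. The second deletes another edge at $y$, using its other endpoint.
\end{itemize}
A double move gains an additional $\de^c$. In the first situation the two momenta are independent. If $y$ is cubic, its constraint gives $\de\an{P\phi,\phi'}\le\ell^C\de^{c/2}$, by \eqref{G3}. If $y$ is active, we spend its credit with $\phi'=1$, and \eqref{G1} gives $\ell^C\int\phi\,\de/(|p_y|+\de)\le\ell^C\de^{1/2}$. In the second situation, the credit of $y$ disappears without being spent.

If we empty $H$ with $g$ double moves, the total factor is thus $\ell^{Cr'}\de^{F-q+cg}$. It remains to do so in such a way that
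\begin{equation}\label{goal}
r'\le Cm_0(g+d+d'+R-2).
\end{equation}

\emph{Step 3: the algorithm.} A \emph{node} is a vertex of degree at least three in $H$. An \emph{arc} is a path between nodes whose intermediate vertices have degree two. It is \emph{marked} if it has intermediate vertices; these are active. A \emph{token} is an active node, a marked arc, or a component that is a cycle. A \emph{bubble} is an arc with both ends at the same node, or a pair of arcs joining the same two nodes of degree three. By Definition \ref{diagram}, every bubble contains an active vertex. At each stage we apply the first rule available:
\begin{enumerate}
\item[(a)] remove a component that is a cycle, by a simple move;
\item[(b)] make a double move;
\item[(c)] delete an arc of a bubble by a simple move;
\item[(d)] make any simple move.
\end{enumerate}

A deletion in a component that is not a cycle leaves $j\ge1$ components, and each of them has lost exactly two half-edges. Such a component is a cycle only if it was a bubble. The deletion creates or destroys at most $Cj$ tokens. It creates at most six bubbles in each new component that is not a cycle.

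Consider rule (c). Since no double move is available, the bubble contains exactly one token, and its outer neighbours are not active. The component is not made of two closed arcs, which would allow a double move. Nor is it made of three parallel arcs. Indeed, with a single token, it would then contain a bubble without active vertex, or a triple edge from a cubic to a quartic vertex, whose fourth edge is a bridge of $\Gamma'$. So rule (c) replaces one token by one marked arc and creates no cycle. The number of bubbles does not increase, unless the result consists of three parallel arcs; then it increases by one, and the next move in that component is double. If the old token was an arc, the intermediate vertices of the new arc form a column.

Consider rule (d). There is no bubble, so no cycle is created. Suppose $j=1$. The two ends of the deleted arc become active nodes or lie on new marked arcs. They do not merge with other tokens, because no double move was available. They give two different tokens, because there was no bubble. So the number of tokens increases by one.

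\emph{Step 4: the count.} Let $D=d+d'+R$. For a deletion, let $j'\le j$ be the number of new components that are not cycles. Only a double move can have $j'=0$. Hence $\sum(j'-1)_+$, and the initial number of components that are not cycles, are at most $2g$.

Contract in $\Gamma'$ each component of the initial graph $H$. The result has no bridge and has cycle rank at most $D$, so that $\sum(\deg-2)\le2D$ in it. A component that is a cycle gives a vertex of degree at least three, by Definition \ref{diagram}. The initial numbers of components, active vertices, tokens and bubbles are therefore $O(g+D)$.

Let $b$ be the number of bubbles. By Step 3, the total increase of $(b-6)_+$ during the algorithm is $O(g)$. Only double moves create cycles, and a deletion that creates $y$ cycles lowers $(b-6)_+$ by at least $y-6-6j'$. So $O(g+D)$ cycles occur in all, and $\sum(j-1)=O(g+D)$. Counting tokens, we deduce that rule (d) is applied $O(g+D)$ times. Consequently, only $O(g+D)$ tokens are created otherwise than by rule (c).

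Follow one of these tokens through consecutive applications of (c). After the first application, the columns obtained form a ladder of $\Gamma'$. By Lemma \ref{short}, there are $O(m_0)$ of them. Hence there are $O(m_0(g+D))$ deletions, and $r'\le Cm_0(g+D)$.

This proves \eqref{goal} unless $R=2$ and $d=d'=0$. In that case the contracted graph above is a cycle. So $H$ is not empty and none of its components is a cycle. Thus $g\ge1$, and \eqref{goal} holds again.
\end{proof}

\subsection{Summation}\label{sum}

\begin{proof}[Proof of Proposition \ref{quasi}]
Let $r$ be the sum of $r'$, the number of insertions, and the number of columns in the interiors with $|p|>\e$. Let $m$ be the total number of columns in the cores.

Take the geometric mean of \eqref{I1} and \eqref{I2}, with a small fixed exponent on \eqref{I2}. The gain in \eqref{I1} pays for $d'$, and Lemma \ref{defect} pays for $d$. With Proposition \ref{ladder}, the part of an amplitude where $Y\ge Y_0$ is at most
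\[
C\,L^{2-R}\e^{-\frac32(R-2)}\ \e^{cr/m_0-C(\vartheta+m_0\theta)r}\,(C_*\tau)^me^{-\beta'Y_0}.
\]
Since $\vartheta=Ce^{-cm_0}$, we can now fix $m_0$, and then $\theta$, so that this is at most
\begin{equation}\label{amp}
C\e^{cr}(C_*\tau)^me^{-\beta'Y_0}.
\end{equation}
There are at most $\ell^{Cr}C^m$ diagrams with given $r$ and $m$, so the sum converges when $\tau$ is small. The only diagram with $r=0$ is the pure loop for $R=2$, whose amplitude is $n_{z,z'}(\e^2t)$. For $R\ge3$ we have $r\ge R$. Cauchy's estimates for $\mathcal K$ now give (iii) and the first part of (i).

In (iv), the sum over the momenta at the root turns $L^{-R}L^{2-R}I$ into a constant to the power $R$ times the integral of $I$. We take a further geometric mean, with exponent $3/4$ on the last statement of Proposition \ref{count}. This removes the factor $\e^{-\frac32(R-2)}$ and gives \eqref{amp} again. The bound on the variance follows from (iii).

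We bound $\M_j$ by its Hilbert--Schmidt norm, computed on the sources $e^{i\nu t}\one_{k=k'}$ with $\nu\in2\pi\de\Z$. The second moment is a sum of diagrams with $R=2$, where the two sources are joined in one distinguished edge. The kernel of this edge is the product of two retarded chains applied to $e^{\pm i\nu t}$. By Lemmas \ref{pure} and \ref{defect}, each of the two factors is a superposition of exponentials. Its mass has $\ell^2$ norm in $\nu$ at most $\e^{-C}$, times $\e^c$ for each insertion. Since $k'$ is fixed, the frequencies can be regarded as shifts. We count this edge as defective and leave it out of $Y$. We obtain \eqref{amp} with an additional factor $\e^{-C}$, and this proves (i).

For (ii), choose $r_0=r_0(B)$ so that the diagrams with $r>r_0$ contribute at most $\e^{11B}$. Let $r\le r_0$. Outside the regular segments and the deep columns there are at most $C(B)$ half-edges. Along the deep columns of a rail, the energy changes by at most $Y+1$. We follow the retarded edges and use conservation of momentum and \eqref{regular}. It follows that every edge has energy at most $C(B)(Y+1)$, except the distinguished edge and the two paths from it to the root. Following one of these paths from a root momentum $k$, we get in the same way $\om(k')\le C(B)(Y+1+\om(k))$.

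In both cases of (ii), this forces $Y\ge E_1/C(B)$ when $A$ is large. Then $e^{-\beta'Y}\le\e^{A^{1/6}/C(B)}$, and (ii) follows from \eqref{amp}.
\end{proof}

\section{Application to the Euler equation}

We write $\|W\|$ for the $L^2$ norm of $u$, and we set
\[
\|W\|_r=\|h\|_{H^{r+1}}+\|\psi\|_{H^{r+1/2}},\qquad\|W\|_*=\|h\|_{L^\infty}+\|\psi\|_{L^\infty}.
\]
Let $X^r$ be the space with norm $\|\cdot\|_r$. A quantity is \emph{moderate} if it is at most $\e^{-C}$, and \emph{negligible} if it is at most $\e^{cB-C}$. We recall that $C$ and $c$ do not depend on $B,Z,A,\tau$. The norms $\|W\|_r$ and $\|u\|_{H^{r+3/4}}$ agree up to moderate factors.

\subsection{A polynomial bound on a high norm}

Set $\mathsf B=(G(h)\psi+\nabla h\cdot\nabla\psi)/(1+|\nabla h|^2)$ and $\mathsf V=\nabla\psi-\mathsf B\nabla h$. Let $\mathsf K$ be the Hessian of $\xi\mapsto\sqrt{1+|\xi|^2}$ at $\nabla h$. The shape derivative formula \cite{Lan} reads $dG(h)[h']\psi=-G(h)(\mathsf Bh')-\nabla\cdot(\mathsf Vh')$. For $w=(h',\psi')$, it gives
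\begin{equation}\label{Hess}
\Ha''(W)[w,w]=\int(\psi'-\mathsf Bh')G(h)(\psi'-\mathsf Bh')+\mathsf K\nabla h'\cdot\nabla h'+2h'\,\mathsf V\cdot\nabla\psi'+\mathsf B(\nabla\cdot\mathsf V)h'^2 .
\end{equation}

\begin{lemma}\label{field}
Let $5\le r\le150$ and $0\le r'\le r$. Consider complex $W$ with $\|\nabla h\|_{L^\infty}\le c$ and $\|W\|_r$ moderate. Then $\F(W)\in X^{r-3/2}$ and $d\F(W):X^{r'}\to X^{r'-3/2}$ are holomorphic in $W$ and moderate, as are their differentials of any fixed order. If $3/2\le r'\le r-1$, then
\begin{equation}\label{ell}
\|w\|_{r'}\le\e^{-C}\big(\|d\F(W)w\|_{r'-3/2}+\|w\|_{r'-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
The product and commutator estimates, followed by interpolation, give
\[
\|af\|_{H^{r'}}\le(C\|a\|_{L^\infty}+\eta)\|f\|_{H^{r'}}+\e^{-C}\|f\|_{L^2}
\]
for any fixed $\eta>0$, when $\|a\|_{H^r}$ is moderate. The projection $\Pi$ commutes with $D_x$. So $(1+\Pi a)^{-1}$ is moderate on $L^2_yH^{r'}_x$, and \eqref{DN} gives the statement on $\F$. The statement on $d\F$ follows by Cauchy's estimates for $r'=r$, by \eqref{Hess} for $r'=0$, and by interpolation in between.

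The same inequality shows that $G(h)-|D|$ and $\mathsf K-1$ are small at top order. By \eqref{Hess}, $d\F(W)w$ equals $(G(h)\psi',\nabla\cdot\mathsf K\nabla h')$ up to terms that gain half a derivative. This proves \eqref{ell}.
\end{proof}

\begin{proposition}\label{top}
Let $W$ be a smooth solution of \eqref{WW} on $[0,t_*]\subset[0,T]$. Assume that $\|W(0)\|_{150}$ and $\sup_t\|W\|_{150-1/4}$ are moderate, and that
\begin{equation}\label{slope}
\|\nabla h\|_{L^\infty}+\|\nabla\partial_th\|_{L^\infty}\le C_*\e\sqrt\ell .
\end{equation}
Then $\sup_t\|W\|_{150}$ is moderate.
\end{proposition}

\begin{proof}
Let $W_i=\partial_t^iW$ and $j=100$. The chain rule writes $W_{i+1}-d\F(W)W_i$ as a sum of higher differentials of $\F$, applied to time derivatives of order less than $i$. At most one of these has order larger than $51$. By Lemma \ref{field} and induction, $W_i$ is moderate in $X^{150-3i/2-1/4}$ for $i\le j$. For $1\le i<j$, the difference $W_{i+1}-d\F(W)W_i$ is then moderate in $X^{150-3(i+1)/2}$. Apply \eqref{ell} to $W_{j-1},\dots,W_1$, and finally to $\nabla_x^2W$. We get
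\[
\|W\|_{150}\le\e^{-C}(1+\|W_j\|_0).
\]

Let $F_j=\partial_t^j(\Ha'(W))-\Ha''(W)W_j$ and $\mathsf E=\frac12\Ha''(W)[W_j,W_j]+\an{F_j,W_j}$. Since the equation is Hamiltonian, $\an{\partial_t^j(\Ha'(W)),W_{j+1}}=0$. Therefore
\[
\frac{d\mathsf E}{dt}=\tfrac12\Ha'''[W_1,W_j,W_j]+\an{\partial_tF_j,W_j}=(j+\tfrac12)\Ha'''[W_1,W_j,W_j]+O(\e^{-C}\|W_j\|_0).
\]
By \eqref{Hess}, and since $\|W_j\|_{-1/4}$ is moderate, $\mathsf E\ge c\|W_j\|_0^2-\e^{-C}$.

The form $\Ha'''[W_1,\cdot,\cdot]$ is obtained by differentiating the coefficients of \eqref{Hess} in time. Only $\int\partial_t\mathsf K\,\nabla h'\cdot\nabla h'$ and $\int\psi'\,dG(h)[\partial_th]\psi'$ are of top order. The other terms are at most $\e^{-C}\|W_j\|_0\|W_j\|_{-1/4}$. The operator $dG(0)[\partial_th]$ is moderate on $L^2$, because $0\le k_1\cdot k_2+|k_1||k_2|\le|k_1+k_2|^2$. By \eqref{DN}, and since $\mathsf K-1$ is quadratic in $\nabla h$, what remains is at most $C\|\nabla h\|_{L^\infty}\|\nabla\partial_th\|_{L^\infty}\|W_j\|_0^2$. Hence
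\[
\frac{d\mathsf E}{dt}\le C_*\e^2\ell\,\|W_j\|_0^2+\e^{-C}.
\]
Gronwall's lemma loses a factor $\e^{-C_*\tau}\le\e^{-1}$.
\end{proof}

\subsection{Estimates on the quasi-solution}

Our approximate solution is $U=(h_U,\psi_U)=\e\chi(\om/E_1)\vq$.

\begin{proposition}\label{event}
On an event $\mathcal E$ of probability at least $1-\e$, the following holds on $[0,T]$.
\begin{enumerate}
\item[(i)] $\|U\|_*\le\e^{3/4}$ and $\|\nabla h_U\|_{L^\infty}+\|\nabla|D|\psi_U\|_{L^\infty}\le C_*\e\sqrt\ell$.
\item[(ii)] $\|U-\e\vq\|$, $\|W(0)-U(0)\|_{150}$ and $\|\partial_tU-\F(U)\|_5$ are negligible.
\item[(iii)] Let $w$ have energies at most $2E$ and solve $\partial_tw=d\F_E(U)w+f+f'$ on $[0,t_*]$, where $f'$ has energies at least $E/2$. Then, with norms in $L^2_{t,x}$ except for $w(0)$,
\[
\|\one_{\om\le E_2}w\|\le\e^{-C}(\|w(0)\|+\|f\|)+\e^{cB-C}(\|f'\|+\|w\|).
\]
\end{enumerate}
\end{proposition}

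\begin{proof}
Take a grid of mesh $\e^{2B}$ in $(t,x)$. It has at most $\e^{-7B}$ points. By hypercontractivity, a Gaussian polynomial of degree $j+1$ has $L^q$ norm at most $q^{(j+1)/2}$ times its $L^2$ norm. We use this with $q=100B$ and $Z\ge10\sqrt q$. Parts (i) and (ii) of Proposition \ref{quasi} and Markov's inequality then give, outside an event of probability $\e^2$, at the times of the grid and for all $j\le N$,
\[
\|v_j\|_*\le\e^{-1/8}5^{-j},\qquad\|\M_j\|\le\e^{-C}5^{-j},\qquad\|\one_{\om\ge E_1}v_j\|+\|\one_{\om\le E_2}\M_j\one_{\om\ge E/2}\|\le\e^{B-C}5^{-j}.
\]
By part (iv), the moments of order $2\lfloor\ell\rfloor$ of $\e^{-1}\nabla h_U$ and $\e^{-1}\nabla|D|\psi_U$ at a point are at most $(C\ell)^{\lfloor\ell\rfloor}$. This gives the second bound of (i) on the grid. The bound on $W(0)-U(0)$ follows from the decay of $n_0$.

Let $\vq(z)=\sum_{j\le N}z^jv_j$. For $|z|\le4$, solve \eqref{eqv} from the value of $\vq(z)$ at a time of the grid. By Lemma \ref{field}, the solution exists up to the next time of the grid, is holomorphic in $z$, and moves by at most $\e^{2B-C}$. Its Taylor coefficients up to order $N$ are the $v_j$. So the bounds above hold at all times, with $C4^{-j}$ in place of $5^{-j}$. This proves (i), and shows that $U-\e\vq$ is negligible.

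The error made by $\vq$ in \eqref{eqv} is the tail of order greater than $N$ of a function that is holomorphic and moderate for $|z|\le2$. It is thus at most $2^{-N}\e^{-C}$. The second time derivative of $\vq$ is moderate, so $\partial_t(U-\e\vq)$ is negligible by interpolation. Hence $\partial_tU-\F_E(U)$ is negligible.

The maps $z\mapsto\F(zU)$ and $z\mapsto\F_E(zU)$ are holomorphic and moderate for $|z|\le\e^{-1/2}$. So $\F(U)$ and $\F_E(U)$ differ negligibly from their Taylor polynomials of degree $B$. These polynomials are equal, because $B^{3/2}E_1\ll E$. This proves (ii).

In the same way, $\sum_{j\le N}\M_j$ is a left inverse of $\partial_t-d\F_E(U)$ on the functions that vanish at $t=0$, up to a negligible operator from $H^1_tL^2_x$ to $L^2_{t,x}$. These operators are causal, so they act on $[0,t_*]$. Applying this to $w-w(0)$ gives (iii).
\end{proof}

\subsection{High frequencies}

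From now on we work on $\mathcal E$. Let $\mathcal L$ be the Taylor polynomial of degree $B$ in $U$ of $d\F(U)$. As above, $d\F(U)-\mathcal L$ is negligible from $X^5$ to $X^{7/2}$. The operator $\mathcal L$ changes momenta by at most $B(2E_1)^{2/3}\ll E_2^{2/3}$. Let $\mathsf P=\one_{\om>E_2}$.

\begin{proposition}\label{high}
Let $w=\mathsf Pw$ solve $\partial_tw=\mathsf P\mathcal Lw+f$ on $[0,t_*]$, with $\|w\|_5$ moderate. Then
\[
\|w(t)\|\le C\|w(0)\|+C\int_0^t\|f\|+\e^{cB-C}.
\]
\end{proposition}

\begin{proof}
Consider the real, translation invariant quadratic forms in $w=\mathsf Pw$ that are homogeneous polynomials of degree $j\le2B$ in a function $U$ with energies at most $4E_1$. For $a\in\{0,1\}$, let $\mathcal Q_j^a$ be the set of those bounded by $\ell^{C_*}\|U\|_*^j\|\om^{a/2}w\|^2$. Such a form only couples momenta of comparable size. A dyadic decomposition therefore shows that Poisson brackets in $w$ satisfy $\{\mathcal Q_i^0,\mathcal Q_j^1\}\subset\mathcal Q_{i+j}^1$.

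On functions with momenta at most $\ell$, the operators $D$ and $|D|$ have norm at most $C\ell$ in $L^\infty$. So the Taylor coefficients of degree $j$ of $\mathsf B$, $\mathsf V$, $\mathsf K$ and $\F$ are bounded in $C^2$ by $\ell^{C_*}\|U\|_*^j$. By \eqref{DN} and \eqref{Hess}, the Hamiltonian of $\mathsf P\mathcal L\mathsf P$ is $\sum\om|w_k^+|^2$ plus elements of $\mathcal Q_j^1$, $1\le j\le B$. The terms of type $w^+w^-$ conserve $\|w\|$. We remove the others by induction on $j$.

Under the free flow of $U$ and $w$, a monomial of type $w^+_kw^+_{k'}$ oscillates with the frequency $\om(k)+\om(k')+\sum\pm\om(q_i)$, where the $q_i$ are the momenta of $U$. This frequency is comparable to $\om(k)$, since $BE_1\ll E_2$. On a dyadic piece $\om(k)\sim\Lambda$, dividing by it amounts to averaging the form along the free flow, against a function $\varphi(s)$ with $\int\an s^C|\varphi|\le C/\Lambda$. The free flow preserves $\|w\|$ and multiplies $\|U\|_*$ by at most $(\an s\ell)^C$. So the division maps these terms of $\mathcal Q_j^1$, and their conjugates, to a form $X\in\mathcal Q_j^0$.

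The time-one flow of $X(U(t))$ is linear, symplectic, and equal to $1+O(\e^{1/2})$ on $L^2$ and on $H^{3/4}$. With the appropriate sign, conjugation by this flow removes the unwanted terms of degree $j$. The new terms come from brackets with $X$ and from the nonlinear part of $\partial_tU$. By Proposition \ref{event}(ii), the latter is a polynomial in $U$ up to a negligible error, and we may multiply it by $\chi(\om/2E_1)$. So the new terms lie in the classes $\mathcal Q_i^1$ with $j<i\le B$, up to a form bounded by $\e^{cB-C}\|\om^{1/2}w\|^2$.

After $B$ steps, only this remainder and $f$ change the $L^2$ norm of the new unknown. The result follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w=W-U$. We choose constants $1\ll b'\ll b$, depending only on $\lambda$ and $n_0$, and then $B\gg b$. Suppose that the solution is smooth on $[0,t_*]\subset[0,T]$ and satisfies there
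\begin{equation}\label{boot}
\|w\|\le\e^b,\qquad\|W\|_{150}\le\e^{-b'} .
\end{equation}
By Proposition \ref{event}, both inequalities are strict at time zero. We now improve them on $[0,t_*]$.

By interpolation, $\|w\|_{150-1/4}\le\e^{b/1000}$ and $\|w\|_5\le\e^{0.9b}$. So $\|W\|_{150-1/4}$ is moderate, with an exponent independent of $b$ and $b'$. We also have $\nabla\partial_th=\nabla|D|\psi_U+O(\e)$ in $L^\infty$, since the nonlinear terms are $O(\ell^{C_*}\e^{3/2})$. So \eqref{slope} follows from Proposition \ref{event}(i). Proposition \ref{top} then improves the second bound in \eqref{boot}, if $b'$ is large.

By Lemma \ref{field} and Proposition \ref{event}(ii),
\[
\partial_tw=\mathcal Lw+f,\qquad\|f\|\le\e^{-C}\|w\|_5^2+\e^{cB-C}\le\e^{1.8b-C}.
\]
Below the energy $E/2$, $\mathcal Lw$ does not see the cutoffs, so it differs negligibly from $d\F_E(U)\one_{\om\le2E}w$. Hence Proposition \ref{event}(iii) applies to $\one_{\om\le2E}w$, with a moderate $f'$. It bounds $\one_{\om\le E_2}w$ in $L^2_{t,x}$ by $\e^{1.8b-C}$.

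Next, apply Proposition \ref{high} to $\mathsf Pw$, with the source $\mathsf P(f+\mathcal L\one_{\om\le E_2}w)$. It gives $\sup_t\|\mathsf Pw\|\le\e^{1.8b-C}$. Finally, $\one_{\om\le E_2}\mathcal L$ is moderate on $L^2$, so integrating the equation gives the same bound for $\sup_t\|\one_{\om\le E_2}w\|$. For $b$ large, this improves the first bound in \eqref{boot}.

By continuity and the local theory, on $\mathcal E$ the solution is smooth on $[0,T]$ and satisfies \eqref{boot}. In particular, $|\e^{-1}u_k^\s-(\vq)_k^\s|\le\e$ on $\mathcal E$ for all $k$ and $\s$.

By Proposition \ref{quasi}(iii) and the formula that expresses moments through cumulants, the moments of order $R$ of $\vq$ equal the sum over pairings in the theorem, up to $C_R\e^c$. This includes the modes of energy above $2E$, where $\vq=0$ and $n\le\e$. The moments of order $2R$ of $\vq$ are bounded, so inserting $\one_{\mathcal E}$ costs $C_R\e^{1/2}$, by the Cauchy--Schwarz inequality. Replacing $\vq$ by $u/\e$ costs $C_R\e$. This proves the theorem.
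\end{proof}

\appendix

\section{Geometry of the resonances}\label{appA}

The function $\om$ is semialgebraic. We use the following facts from \cite{BCR}. In a semialgebraic family of sets, the number of connected components is bounded. In particular, a curve in such a family has length at most a constant times the sum of the measures of its two projections. A positive semialgebraic function of $\rho$ is bounded below by a power of $\rho$ near zero.

Let $\Omega=\s_1\om(q)+\s_2\om(k-q)-\s\om(k)$. For dyadic $r$, let $D_r$ be the set of $q$ with $r/2\le\min(|q|,|k-q|)\le2r$. On $D_r$, we have $k_{\min}\sim\min(r,|k|)$ and $k_{\max}\sim\max(r,|k|)$.

\begin{lemma}\label{geom}
Let $\alpha\in\R$, and let $F$ be supported in $D_r$ with $|F|+r|\nabla F|\le1$. Then
\[
\int_{D_r}\de_0(\Omega-\alpha)\,dq+\Big|\int\frac{F\,dq}{0+i\Omega}\Big|\le\frac{Cr^2}{k_{\min}k_{\max}^{1/2}} .
\]
\end{lemma}

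\begin{proof}
We have $|\nabla\om(a)-\nabla\om(b)|\sim|a-b|(|a|+|b|)^{-1/2}$. Therefore
\begin{equation}\label{grad}
|\nabla_q\Omega|\sim|k|\,k_{\max}^{-1/2}\quad\text{if }\s_1\ne\s_2,\qquad|\nabla_q\Omega|\sim|2q-k|\,k_{\max}^{-1/2}\quad\text{if }\s_1=\s_2 .
\end{equation}
The only critical point is $q=k/2$, with $\s_1=\s_2$. It is a nondegenerate extremum, and $|\Omega|\ge(1-2^{-1/2})\om(k)$ there. In dimension two, a small neighbourhood of it contributes $O(|k|^{1/2})$ to both integrals.

On the rest of $D_r$, $|\nabla\Omega|$ has a constant order of magnitude, at least $k_{\min}k_{\max}^{1/2}/r$, and $r|\nabla^2\Omega|\le C|\nabla\Omega|$. We rescale $q$ by $r$ and take $\Omega$ as a coordinate.
\end{proof}

Summing over $r$ and using also the trivial bound $|D_r|\le Cr^2$, we obtain \eqref{G1}, \eqref{G2} and the first part of \eqref{G3}. For the second part, we need the following transversality.

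\begin{lemma}\label{trans}
There is $C_1$ such that the following holds for small $\rho$. For $\rho\le|k|\le1$, $|e|=1$ and $a,a'\in\R$, the set
\[
\big\{q:\ \rho\le|q|,|q-k|\le1,\quad\om(q)\pm\om(q-k)=a,\quad|e\cdot\nabla\om(q)-a'|\le\rho^{C_1}\big\}
\]
has length at most $C\rho^3$.
\end{lemma}

\begin{proof}
The map $\nabla\om$ is a homeomorphism of the plane, and an analytic diffeomorphism outside the origin. So $\Sigma=\{e\cdot\nabla\om=a'\}$ is the preimage of a line. We claim that $\om(q)\pm\om(q-k)$ is constant on no arc of $\Sigma$. Otherwise it is constant on a component of $\Sigma\setminus\{0,k\}$.

If this component is bounded, it is the segment $(0,k)$, and $s^{3/2}\pm(1-s)^{3/2}$ is not constant. If it is unbounded, the sign must be minus. Then $k\cdot\nabla\om(q)$ is an affine function on the image half-line, while $\om(q)-\om(q-k)-k\cdot\nabla\om(q)$ is strictly negative and tends to zero at infinity. Their sum is not constant. This proves the claim.

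Replace $\rho^{C_1}$ by a tolerance $\eta\in[0,1]$. For $\eta=0$ the set is finite, by the claim. By compactness, for each $\rho$ there is $\eta>0$ such that no projection of any of these sets on an axis contains an interval of length $\rho^3$. The supremum of these $\eta$ is a positive semialgebraic function of $\rho$, so it exceeds a power of $\rho$. Each projection has boundedly many components, and the bound on the length follows.
\end{proof}

\begin{proof}[Proof of the second part of \eqref{G3}]
Up to a bounded kernel, $P$ is dominated by an average of kernels $Ck_{\min}^{5/4}\de_0(\Omega-\alpha)$. By scaling, it suffices to treat such a kernel $P(k_1,k_2)$, with $k_3=-k_1-k_2$ and all $|k_i|\le1$. Its row and column integrals are bounded, by Lemma \ref{geom}. We prove that, for all small $\rho$,
\begin{equation}\label{Nash}
\|Pf\|_2\le C\rho^{1/4}\|f\|_2+\rho^{-C}\|f\|_1 .
\end{equation}
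Optimizing in $\rho$ then gives the result.

By Schur's test, the region $k_{\min}\le\rho$ has norm at most $C\rho^{1/4}$. Outside it, consider the region $|k_2-k_3|\le\rho^2$. For fixed $k_2$, the variable $k_1$ lies in a disc of radius $\rho^2$, where $|\nabla_{k_1}\Omega|\ge c\rho$ by \eqref{grad}. So this region has norm at most $C\rho^{1/2}$. The same holds for the region $|k_1-k_3|\le\rho^2$.

Let $P_0$ be the rest of $P$. On its support, both partial gradients of $\Omega$ are at least $c\rho^2$. The kernel of $P_0^*P_0$ at $(k_2,k_2')$ is an integral over $k_1$ of two Dirac masses, with Jacobian
\[
J=\nabla_{k_1}\Omega(k_1,k_2)\wedge\nabla_{k_1}\Omega(k_1,k_2').
\]
The part where $|J|\ge\rho^{C_1+3}$ is a sum of boundedly many terms, each at most $\rho^{-C}$.

In the other part, fix $k_1$ and $k_2$, and let $e$ be a unit vector orthogonal to the first gradient. Then $-k_1-k_2'$ lies in a set of the form in Lemma \ref{trans}. The integral over $k_2'$ is thus at most $C\rho^{-2}\rho^3$. By symmetry and Schur's test, this part has norm at most $C\rho$. This proves \eqref{Nash}.
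\end{proof}

\section{The kinetic equation}\label{appB}

All the bounds below hold with or without the cutoffs, uniformly in $E$. Let $\mathcal Z$ denote $k\cdot\nabla$ or $k^\perp\cdot\nabla$. These vector fields are also used for gravity waves in \cite{DIP3}. Set
\[
\|f\|_{b,j}=\max_{a\le j}\ \sup_k\ \an k^{10}e^{b\om(k)}|\mathcal Z^af(k)| .
\]
Identify $\R^2$ with $\mathbb C$, and substitute $k_1=k\zeta$ in $Q$ and $\gamma$. By homogeneity and rotation invariance, $\mathcal Z$ then acts only on $f$, on the cutoffs, and on a power of $|k|$.

The explicit formula for the cubic coefficient shows that $|V|+r|\nabla_qV|\le Ck_{\min}^{5/4}k_{\max}$ on $D_r$. So, by Lemma \ref{geom}, and with $F$ as in that lemma,
\begin{equation}\label{dyadic}
\int_{D_r}|V|^2\de_0(\Omega)\,dq+\Big|\int\frac{|V|^2F\,dq}{0+i\Omega}\Big|\le C\om(k)r^{7/2}.
\end{equation}
On the resonant set, $\om(k)\le\om(k_1)+\om(k_2)$. On $D_r$, $\an{k_1}\an{k_2}\ge c\an k\an r$. We sum over $r$ and use \eqref{V} for the quartic term. For $j\le2$, we get
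\[
|\mathcal Z^jQ[f]|\le C\om\an k^{-10}e^{-b\om}\|f\|_{b,j}^2,\qquad|\gamma[f]|+|\mathcal Z\gamma[f]|\le C\om\|f\|_{0,2}.
\]

In $\gamma^\s[f](k)+\gamma^{-\s}[f](-k)$, with $f^\s(k)=n(\s k)$, the principal values and the quartic terms cancel. What remains is the loss rate in \eqref{ZF}, which loses no derivative. So the right side of \eqref{ZF} is a bilinear map from $\|\cdot\|_{b,2}$ to $\|\cdot\|_{b',2}$, of norm at most $C/(b-b')$ for $b'<b<\beta_0$. Under this hypothesis, the abstract Cauchy--Kovalevskaya theorem \cite{Nis} gives a unique solution $n$ in this scale of spaces, holomorphic for $|s|\le s_0$ and bounded in $\|\cdot\|_{\beta_0/2,2}$.

Let $n_E$ be the solution with the cutoffs. The difference $n-n_E$ solves a linear equation of the same type. Its source only involves interactions in which some energy exceeds $E$, so it is $O(e^{-cE})$ in $\|\cdot\|_{\beta_0/4,2}$. After decreasing $s_0$, we get $|n-n_E|\le Ce^{-cE}\le\e^c$.

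Finally, insert $n^\s_{z,z}(s,k)=n_E(z^2s,\s k)$ in the terms $\gamma$ of \eqref{nzz}. They become known coefficients, bounded by $C\om$ together with their images under $\mathcal Z$. The same theorem, in the norms $\|\cdot\|_{b,1}$, solves \eqref{nzz} for $|s|\le c/Z^2$, holomorphically in $(s,z,z')$. By uniqueness, the solution for $z=z'$ is the function we inserted. This proves \eqref{kin}, with $\beta=\beta_0/100$.

\end{document}
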